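\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\T{\mathbb T}
\newcommand\PP{\mathbb P}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\ind{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\Var{\operatorname{Var}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\gap{\operatorname{gap}}

\begin{document}

\title{The glass transition of the Kob--Andersen model\\ on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Kob--Andersen lattice gas a particle may jump only if it has few occupied neighbours both before and after the jump. Toninelli, Biroli and Fisher predicted that on the Bethe lattice the gas passes abruptly from a phase in which all particles diffuse to a partially frozen phase. We prove this on the regular tree and on random regular graphs, with the same explicit critical density. On the tree, at every density below the critical one, the spectral gap is positive and a tagged particle escapes at linear speed. On a random regular graph with $n$ vertices, in the cases where the transition is first order, the gas started from a typical configuration mixes in time $n^{o(1)}$ below the critical density. Above it, a linear number of particles never move.
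\end{abstract}

\maketitle

\section{Introduction}

Kinetically constrained lattice gases model the way in which a dense liquid turns into a glass. Their equilibrium measures are trivial, so any transition is a purely dynamical one. The standard example is due to Kob and Andersen~\cite{KA}. Let $G=(V,E)$ be a $(k+1)$-regular graph and fix an integer $s$ with $1\le s\le k-1$. In a configuration $\eta\in\{0,1\}^V$ a vertex $x$ is \emph{occupied} if $\eta_x=1$ and \emph{vacant} otherwise. Write $\eta^{xy}$ for the result of exchanging $\eta_x$ and $\eta_y$. The exchange across an edge $xy$ is \emph{legal} if $x$ has at least $s$ vacant neighbours other than $y$, and $y$ has at least $s$ vacant neighbours other than $x$. Let $c_{xy}(\eta)$ be the indicator of this condition, which does not involve $\eta_x$ or $\eta_y$. The \emph{Kob--Andersen (KA) process} performs each legal exchange at rate one. It is reversible for the product measure $\mu=\mu_\rho$ of any density $\rho\in(0,1)$, with Dirichlet form
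\[
\cD_\mu(f)=\frac12\sum_{e\in E}\mu\bigl(c_e(\nabla_ef)^2\bigr),\qquad \nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta).
\]
A particle is \emph{frozen} if no finite sequence of legal exchanges moves it.

Early simulations suggested that the dynamics on the cubic lattice is arrested at a density below one. Toninelli, Biroli and Fisher~\cite{TBF1,TBF2} showed that it is not. The tagged particle and the relaxation time on $\mathbb Z^d$ were later shown to be diffusive~\cite{BT,MST}. For the `Bethe lattice', which in the physics literature means either the $(k+1)$-regular tree $\T$ or a random $(k+1)$-regular graph, the picture in~\cite{TBF1,TBF2} is quite different. From recursions for the probability that a site is blocked, they predicted a transition between a phase in which all particles diffuse and a partially frozen phase, with a jump in the density of frozen particles.

A recursion of this kind says which particles can move in principle. It does not say how fast they move, and it does not apply directly to a finite graph. For the non-conservative Fredrickson--Andersen spin models on $\T$, Martinelli and Toninelli~\cite{MT} proved that the spectral gap is positive throughout the ergodic phase. For the unconstrained exclusion process on $\T$, the tagged particle has positive speed~\cite{CCGS}. As far as we know, neither result was available for the KA process, and its threshold had not been established on random regular graphs. We settle these three questions.

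To state the results we need a recursion, which is our formulation of the blocking calculation in~\cite{TBF2}. An \emph{arc} is an ordered pair $(u,p)$ of adjacent vertices, and its \emph{children} are the $k$ arcs $(w,u)$ with $w\ne p$. Suppose that each child has a \emph{level} in $\{0,1,2,3\}$, and let $N_j$ be the number of children of level at least~$j$. We assign to $(u,p)$ the level
\begin{equation}\label{eq:rule}
\Psi=\begin{cases}
3&\text{if $u$ is occupied, and $N_2\ge k-s+1$ or $N_1=k$;}\\
2&\text{if $u$ is occupied, $N_2=k-s$ and $N_1<k$;}\\
1&\text{if $u$ is vacant and $N_3\ge k-s+1$;}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Informally, a positive level means that $u$ cannot change while $p$ keeps a particle. Level~$3$ means that the particle at $u$ is also stuck if $p$ is a permanent vacancy. Note that $\Psi$ is non-decreasing in $\eta_u$ and in the levels of the children. Start with $\ell_0\equiv3$, and obtain $\ell_{t+1}$ by applying $\Psi$ to $\ell_t$ at every arc. Then $\ell_t$ decreases to a fixed point $\ell$ of $\Psi$. For a vertex $x$, let $\bar N_j(x)$ count the $k+1$ arcs $(w,x)$ with $\ell(w,x)\ge j$, and put
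\begin{equation}\label{eq:F1}
F_1(\eta)=\bigl\{x:\ \eta_x=1,\text{ and }\bar N_2(x)\ge k+1-s\text{ or }\bar N_1(x)=k+1\bigr\}.
\end{equation}

On $\T$, under $\mu_\rho$, the levels of the children of an arc are independent. We describe the law of a level by its three tail probabilities, and write $M_\rho$ for the polynomial map that $\Psi$ induces on such laws. The vector $a(\rho)=(a_1,a_2,a_3)$ with $a_j=\mu_\rho(\ell\ge j)$ is the largest fixed point of $M_\rho$. Fix a vertex $o\in\T$ and define
\[
\varphi(\rho)=\mu_\rho(o\in F_1),\qquad \rho_c=\inf\{\rho:\varphi(\rho)>0\}.
\]
The function $\varphi$ is non-decreasing and is a polynomial in $\rho$ and $a(\rho)$. For example, when $k=3$ and $s=1$ the fixed point equations are
\[
a_2=\rho\bigl(3a_2^2-2a_2^3+3a_2z^2+z^3\bigr),\qquad z=a_1-a_2=(1-\rho)a_3^3,\qquad a_3=\rho a_1^3 .
\]
Numerically $\rho_c\approx0.8888$, and at that density about $74\%$ of the particles freeze at once.

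Let $\gap(\rho)$ be the infimum of $\cD_\mu(f)/\Var_\mu(f)$ over non-constant local functions $f$ on $\{0,1\}^\T$. It is the exponential rate at which the process relaxes in $L^2(\mu)$.

\begin{theorem}\label{thm:tree}
Let $1\le s\le k-1$. Then $0<\rho_c<1$, and on $\T$ the vertex $o$ holds a frozen particle with probability $\varphi(\rho)$.
\begin{itemize}
\item[(a)] If $\rho<\rho_c$ then $\gap(\rho)>0$.
\item[(b)] If $\rho>\rho_c$ then the stationary process is not ergodic.
\item[(c)] If $s\le k-2$ then $\varphi(\rho_c)>0$, the process is not ergodic at $\rho_c$, and $\gap(\rho)\to0$ as $\rho\uparrow\rho_c$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:tagged}
Let $1\le s\le k-1$ and $\rho<\rho_c$. Start the process on $\T$ from $\mu_\rho(\,\cdot\mid\eta_o=1)$, and let $X_t$ be the position of the particle that starts at $o$. There is a constant $v>0$ such that $\liminf_{t\to\infty}\operatorname{dist}(o,X_t)/t\ge v$ almost surely.
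\end{theorem}

On a graph with $n$ vertices, let $\nu$ be the uniform measure on configurations with $\lfloor\rho n\rfloor$ particles, and let $P_t$ be the transition kernel. The chain need not be irreducible, so we start it from a typical configuration. Write $\varphi(\rho-)$ for the left limit of $\varphi$ at $\rho$.

\begin{theorem}\label{thm:random}
Let $1\le s\le k-2$, and let $G$ be a uniformly random $(k+1)$-regular graph on $n$ vertices.
\begin{itemize}
\item[(a)] If $\rho<\rho_c$, there is a constant $C$ such that whp\footnote{With high probability, that is, with probability $1-o(1)$ as $n\to\infty$.}
\[
\sum_\eta\nu(\eta)\,\|P_t(\eta,\cdot)-\nu\|_{\mathrm{TV}}=o(1)\qquad\text{for }t=\exp\bigl(C(\log\log n)^3\bigr).
\]
In particular, one communicating class has $\nu$-measure $1-o(1)$.
\item[(b)] If $\rho>\rho_c$, $\eps>0$ and $\eta\sim\nu$, then whp the number of frozen particles lies between $(\varphi(\rho-)-\eps)n$ and $(\varphi(\rho)+\eps)n$. Moreover, whp the communicating class of $\eta$ has $\nu$-measure $e^{-\Omega(n)}$.
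\end{itemize}
\end{theorem}

We do not determine the rate at which the gap closes, and we do not expect the time bound in Theorem~\ref{thm:random}(a) to be optimal.

\subsection{Proof outline}
We first show that the levels describe the dynamics exactly. A low level yields a finite sequence of legal exchanges that vacates a vertex, and the set $F_1$ is frozen in every regular graph.

For the spectral gap we split the variance into one term for each vertex, and allow a long-range constraint to fail with small probability. Both steps follow Martinelli and Toninelli~\cite{MT}. Their argument resamples single spins, which is impossible when particles are conserved. Instead we exchange a vertex with each of its $k$ children. This passes its share of the variance to the next generation with a factor $1/k$, and the resulting inequality closes.

On a finite graph below $\rho_c$, the probability that an exchange cannot be arranged within distance $t$ is doubly exponentially small in~$t$. So distance $O(\log\log n)$ suffices for all edges at once. We arrange the exchange while disturbing very few vertices at any one time, by undoing auxiliary moves as in Bennett's reversible computation~\cite{Ben}. This compares the process with simple exclusion up to a factor $n^{o(1)}$. The exceptional configurations are harmless because the starting point is averaged.

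Above $\rho_c$ we use the method that Riordan~\cite{Rio} introduced for the $k$-core; see also Jerrum and Makai~\cite{JM} for a two-colour version. After a slight increase in density, blocking structures can be chosen to survive the loss of any one leaf. The few places where a local approximation to such a structure fails then cannot start a large cascade.

\subsection{Organisation of the paper}
The theorems rest on three propositions. The first is proved in Section~\ref{sec:tree}.

\begin{proposition}\label{prop:poincare}
Let $\rho<\rho_c$. There is a constant $C$ such that, for all local $f$ and with $\mu^o=\mu(\,\cdot\mid\eta_o=1)$,
\[
\Var_\mu(f)\le C\,\cD_\mu(f),\qquad \Var_{\mu^o}(f)\le C\sum_{e\not\ni o}\mu^o\bigl(c_e(\nabla_ef)^2\bigr).
\]
\end{proposition}

Call a sequence of $(k+1)$-regular graphs on $n\to\infty$ vertices \emph{admissible} if, for some constant $c>0$,
\begin{itemize}
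\item every ball of radius $c\log n$ spans at most one cycle; and
\item the second largest adjacency eigenvalue is at most $k+1-c$.
\end{itemize}
A random regular graph has these two properties whp, by~\cite[Lemma~2.1]{LS} and~\cite{Fri} respectively. We prove Theorem~\ref{thm:random} for every admissible sequence.

\begin{proposition}\label{prop:compare}
Let $s\le k-2$ and $\rho<\rho_c$, and let $G$ be admissible. For large $n$ there are events $\cG_e$, $e\in E$, such that $\cG_e$ does not depend on the ends of $e$, $\nu(\cG_e^{\mathrm c})\le n^{-5}$, and for all $f$
\[
\sum_{e\in E}\nu\bigl(\ind_{\cG_e}(\nabla_ef)^2\bigr)\le\exp\bigl(O((\log\log n)^3)\bigr)\,\cD_\nu(f).
\]
\end{proposition}

\begin{proposition}\label{prop:frozen}
Let $\rho>\rho_c$ and $\eps>0$, and let $G$ be admissible. If $\eta\sim\mu_\rho$ then whp $|F_1(\eta)|\ge(\varphi(\rho-)-\eps)n$.
\end{proposition}

These two are proved in Section~\ref{sec:graphs}, and the theorems are deduced in Section~\ref{sec:proofs}. Constants may depend on $k$, $s$, $\rho$ and $c$.

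\section{A recursion on the tree}\label{sec:tree}

Put $K=\binom k2$ and $a_{j,t}=\mu_\rho(\ell_t\ge j)$ on $\T$. Since $\rho a_1^{k+1}\le\varphi\le(k+1)a_1$, we have $\varphi(\rho)>0$ exactly when $a_1(\rho)>0$. Each of $a_j$ and $\varphi$ is a decreasing limit of continuous non-decreasing functions of $\rho$, and so is right-continuous.

\begin{lemma}\label{lem:decay}
We have $0<\rho_c<1$. If $\rho<\rho_c$ then $a_{1,t}\to0$ exponentially fast. If $s\le k-2$ then $\varphi(\rho_c)>0$.
\end{lemma}

\begin{proof}
A positive level requires $N_1\ge k-s$, and at a vacant vertex it requires $N_1\ge2$. Hence
\begin{equation}\label{eq:decay}
a_{1,t+1}\le k\rho\,a_{1,t}+Ka_{1,t}^2,\qquad\text{and}\qquad a_{1,t+1}\le Ka_{1,t}^2\quad\text{if }s\le k-2 .
\end{equation}
If $\ell_2(u,p)>0$ then $u$ or one of its children is occupied, so $a_{1,2}\le(k+1)\rho$. By \eqref{eq:decay}, $a_1=0$ for small $\rho$.

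If an occupied vertex has level below~$2$, then at least two children have level below~$2$. So $z_t=1-a_{2,t}$ satisfies $z_0=0$ and $z_{t+1}\le1-\rho+Kz_t^2$. For $\rho$ near~$1$ this gives $z_t\le2(1-\rho)$ for all $t$, and hence $\rho_c<1$.

If $s=k-1$ then $a_{2,t+1}\ge\rho(1-(1-a_{2,t})^k)$, which shows that $\rho_c\le1/k$. In all cases, therefore, \eqref{eq:decay} turns $a_{1,t}\to0$ into exponential decay when $\rho<\rho_c$. Finally, if $s\le k-2$ then \eqref{eq:decay} gives $a_1\ge1/K$ for all $\rho>\rho_c$, and right-continuity gives the same at~$\rho_c$.
\end{proof}

The next two lemmas hold in any $(k+1)$-regular graph. The non-backtracking walks from $u$ whose first step is not to $p$ form a $k$-ary tree, the \emph{tree of the arc} $(u,p)$, with $u$ in generation~$0$. The value $\ell_t(u,p)$ is determined by generations $0,\dots,t-1$. When $p$ is understood we speak of the level and the children of~$u$.

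Suppose that these $t$ generations consist of distinct vertices other than~$p$. A sequence of exchanges is \emph{internal} if it uses only edges of this finite tree, and each of its constraints is met by vacancies in this tree. An internal sequence is legal whatever happens elsewhere, and so is its reverse.

\begin{lemma}\label{lem:moves}
In this situation the following hold.
\begin{itemize}
\item[(a)] If $\ell_t(u,p)\le2$, then $u$ can be vacated by a sequence that is internal except that it may count $p$ as a vacancy.
\item[(b)] If $\ell_t(u,p)\le1$, then $u$ can be vacated by an internal sequence.
\item[(c)] If $\ell_t(u,p)=0$, then some internal sequence ends with $u$ and $s$ of its children vacant.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $t$, the case $t=0$ being vacuous. If $u$ is vacant then only (c) needs proof. Level~$0$ then means that at least $s$ children have level at most~$2$. We vacate them by (a), with $u$ as their vacant parent.

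Let $u$ be occupied with level at most~$2$. Then $N_1<k$ and $N_2\le k-s$. So some child $y$ has level~$0$, and $s-1$ other children have level at most~$1$. Apply (c) to $y$ and (b) to these others. If $p$ is vacant, the exchange across $uy$ is now legal, which proves (a). If the level of $u$ is at most~$1$, then it is~$0$ and $N_2\le k-s-1$. Now there are $s$ such other children, so $p$ is not needed. After the exchange, $u$ and these $s$ children are vacant. This proves (b) and~(c).
\end{proof}

We shall use the lemma as follows. Let $xy$ be an edge. Suppose that $s$ further neighbours of $x$ and $s$ further neighbours of $y$ can be vacated by internal sequences, in disjoint trees that avoid $x$ and~$y$. Run these sequences, exchange across $xy$, and run them in reverse. This is a legal path from $\eta$ to $\eta^{xy}$, which we call a \emph{swap}.

\begin{lemma}\label{lem:frozen}
Every particle in $F_1(\eta)$ is frozen, and almost surely never moves in the process started from~$\eta$. Conversely, suppose that the ball of radius $t$ about an occupied vertex $x$ is a tree, and that $x$ fails the condition in \eqref{eq:F1} with $\ell_t$ in place of $\ell$. Then the particle at $x$ is not frozen.
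\end{lemma}

\begin{proof}
Let $F_0$ be the set of vacant $x$ with $\bar N_3(x)\ge k+2-s$, and put $F=F_0\cup F_1$. We claim that
\begin{itemize}
\item[(i)] each $x\in F_0$ has at least $k+2-s$ neighbours in $F_1$;
\item[(ii)] each $x\in F_1$ has at least $k+1-s$ neighbours in $F_1$, or has all its neighbours in $F$.
\end{itemize}

Let $x\in F_0$. By \eqref{eq:rule}, every arc $(x,w)$ has level~$1$. If $\ell(w,x)=3$ then $w$ is occupied, and either $k+1-s$ of its incoming arcs have level at least~$2$ or all of them have positive level. Thus $w\in F_1$, which proves (i).

Let $x\in F_1$. By \eqref{eq:rule}, every arc $(x,w)$ has level at least~$2$. Hence $\ell(w,x)\ge2$ implies $w\in F_1$, and (ii) follows if $\bar N_2(x)\ge k+1-s$. Otherwise $\bar N_1(x)=k+1$, so every arc $(x,w)$ has level~$3$. Then $\ell(w,x)=1$ implies $w\in F_0$, and all neighbours of $x$ lie in~$F$.

Now consider a configuration that agrees with $\eta$ on $F$, and a jump from an occupied vertex $u$ to a vacant vertex~$y$. If $y\in F$, then by (i) it has at most $s-1$ vacant neighbours. If $y\notin F$ and $u\in F$, then by (ii) $u$ has at most $s-1$ vacant neighbours other than~$y$. In both cases the jump is illegal, so $F_1$ is frozen.

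The same argument shows that a vertex of $F$ can change only after another vertex of $F$ within distance two has changed. In the usual construction of the process from Poisson clocks, this would give an infinite chain of clock rings at bounded distances and decreasing times. Almost surely there is no such chain.

For the converse, one neighbour of $x$ has $\ell_t=0$ and $s$ others have $\ell_t\le1$. By Lemma~\ref{lem:moves}, the particle can be made to jump to the first of these.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
We treat the two inequalities together. For the first, direct $\T$ away from a fixed end. For the second, direct $\T\setminus\{o\}$ away from $o$, and write $\mu$ for $\mu^o$. In both cases every vertex has $k$ children and at most one parent. Order the vertices linearly so that earlier generations come first. Norms and inner products are in $L^2(\mu)$.

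Let $\chi_x=(\eta_x-\rho)/\sqrt{\rho(1-\rho)}$, and expand $f=\sum_S\hat f(S)\chi_S$ in the orthonormal basis $\chi_S=\prod_{x\in S}\chi_x$. Put
\[
g_x=\sum_{S:\max S=x}\hat f(S)\chi_{S\setminus\{x\}},\qquad W_x=\|g_x\|^2 .
\]
Then $g_x$ depends only on vertices before $x$, and
\[
\langle f,g_x\chi_x\rangle=W_x,\qquad \sum_xW_x=\Var(f).
\]

Fix an integer $L$, and let $\Delta_x$ consist of $x$ and its descendants within distance $L+1$. For a child $y$ of $x$, let $\cG_{xy}$ be the event that $\ell_L=0$ at all children of $y$ and at all children of $x$ other than~$y$. This event depends only on $\Delta_x\setminus\{x,y\}$, and it fails with probability at most $\delta=2ka_{1,L}$. With $h=g_x(\chi_x-\chi_y)$ we have
\begin{equation}\label{eq:three}
W_x=\langle f,g_x\chi_y\rangle+\langle f,h\ind_{\cG_{xy}^{\mathrm c}}\rangle+\langle f,h\ind_{\cG_{xy}}\rangle .
\end{equation}

We bound the three terms in turn. The function $g_x\chi_y$ has norm $\sqrt{W_x}$, and its expansion involves only sets with maximum~$y$. So the first term is at most $\sqrt{W_xW_y}$.

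By independence, $h\ind_{\cG_{xy}^{\mathrm c}}$ has squared norm at most $2\delta W_x$. Every set in its expansion contains $x$ or $y$, and consists of vertices that precede $x$ or lie in $\Delta_x$. Its maximum therefore lies in $\Delta_x$, and the second term is at most $(2\delta W_x\sum_{z\in\Delta_x}W_z)^{1/2}$.

The function $h\ind_{\cG_{xy}}$ changes sign when $\eta_x$ and $\eta_y$ are exchanged. So the third term equals $-\frac12\langle\nabla_{xy}f,h\ind_{\cG_{xy}}\rangle$, which is at most $\sqrt{W_x/2}\,\|\ind_{\cG_{xy}}\nabla_{xy}f\|$.

Average \eqref{eq:three} over the $k$ children $y$ and use the Cauchy--Schwarz inequality. This gives
\[
\sqrt{W_x}\le\Bigl(\frac1k\sum_yW_y\Bigr)^{1/2}+\Bigl(2\delta\sum_{z\in\Delta_x}W_z\Bigr)^{1/2}+\Bigl(\frac1{2k}\sum_y\|\ind_{\cG_{xy}}\nabla_{xy}f\|^2\Bigr)^{1/2}.
\]
Now take $\ell^2$ norms in~$x$. Each vertex has at most one parent and lies in at most $L+2$ of the sets $\Delta_x$, so
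\begin{equation}\label{eq:closed}
\Bigl(1-k^{-1/2}-\sqrt{2\delta(L+2)}\Bigr)\sqrt{\Var(f)}\le\Bigl(\frac1{2k}\sum_{x}\sum_y\|\ind_{\cG_{xy}}\nabla_{xy}f\|^2\Bigr)^{1/2}.
\end{equation}
By Lemma~\ref{lem:decay} we can fix $L$ so that the factor on the left is positive.

Since $s\le k-1$, on $\cG_{xy}$ there is a swap from $\eta$ to $\eta^{xy}$ that uses only edges and vacancies in $\Delta_x$. Choose it as a function of $\eta|_{\Delta_x}$, with no repeated configuration. Its length is at most $Q=2^{|\Delta_x|}$. All configurations on it have the same weight under $\mu$ on $\Delta_x$, and each configuration lies on at most $Q$ such paths. By Cauchy--Schwarz along the path,
\[
\|\ind_{\cG_{xy}}\nabla_{xy}f\|^2\le Q^2\sum_{e\subset\Delta_x}\mu\bigl(c_e(\nabla_ef)^2\bigr).
\]
Each edge lies in at most $L+1$ sets $\Delta_x$, so the result follows from \eqref{eq:closed}.
\end{proof}

We finish the section with the robust form of the recursion that is needed above $\rho_c$. Take a $k$-ary tree with occupation variables in generations $0,\dots,D-1$ and levels on its leaves, which form generation~$D$. Let $\Psi_D$ be the level that \eqref{eq:rule} produces at the root. Let $\Psi_D^*$ be the smallest value of $\Psi_D$ obtainable by resetting the level of one leaf to~$0$. This is again non-decreasing in all its inputs. Write $M^*_{\rho,D}(b)$ for the law of $\Psi_D^*$ when the occupation variables have law $\mu_\rho$ and the leaf levels are independent with law~$b$. Laws are compared through their tail probabilities.

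\begin{lemma}\label{lem:robust}
Let $\rho_c<\rho'<\rho$, and suppose that $a(\cdot)$ is continuous at $\rho'$. Then $M^*_{\rho,D}(a(\rho'))\ge a(\rho')$ for some~$D$.
\end{lemma}

\begin{proof}
Write $b=a(\rho')$. Take $\eta'\sim\mu_{\rho'}$ on the infinite $k$-ary tree. Obtain $\eta''\sim\mu_{\rho''}$ by deleting each particle independently with probability $\xi=1-\rho''/\rho'>0$. Evaluate $\Psi_D^*$ on $\eta'$, using the levels $\ell$ of $\eta'$ in generation~$D$, and let $w$ be a leaf that attains the minimum.

With probability at least $1-(1-\xi^2)^{\lfloor D/2\rfloor}$, some two consecutive ancestors of $w$ are both vacant in $\eta''$. The lower of the two then has level at most~$1$ whatever lies below it, while the upper one depends only on which of its children have level~$3$. So resetting $w$ does not affect the level of the root in $\eta''$. By monotonicity, that level is at most $\Psi_D^*$. Letting $D\to\infty$ and then $\rho''\uparrow\rho'$, we obtain
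\[
\liminf_{D\to\infty}M^*_{\rho',D}(b)\ge b .
\]

When one leaf is reset, each child of the root keeps at least its own robust value. Hence $M^*_{\rho,D+1}(b)\ge M_\rho(M^*_{\rho',D}(b))$. It is now enough to show that $M_\rho(b)>M_{\rho'}(b)=b$ in every coordinate. Note that $0<\rho'b_1^k\le b_2<1$. Filling a vacant root raises its level from at most~$1$ to~$3$ if $N_1=k$, and from~$0$ to at least~$2$ if $N_2=k-s$. Both events have positive probability, which completes the proof.
\end{proof}

\section{From the tree to random graphs}\label{sec:graphs}

We begin below $\rho_c$, with $s\le k-2$. The paths used for Proposition~\ref{prop:poincare} are too wasteful at depth $\log\log n$, so we construct better ones.

Fix $t_0$ with $a_{1,t_0}\le1/(2K)$. Call a vertex of a $k$-ary tree \emph{$0$-good} if $\ell_{t_0}=0$ there, and \emph{$(i+1)$-good} if at least $s+1$ of its children are $i$-good. Let $q_i$ be the probability under $\mu_\rho$ that a vertex is not $i$-good. As $k-s\ge2$, we have $q_{i+1}\le Kq_i^2$, and so
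\begin{equation}\label{eq:double}
q_i\le2^{-2^i}.
\end{equation}

\begin{lemma}\label{lem:economical}
There is a constant $C$ such that every $i$-good vertex $u$ can be vacated by an internal sequence in the first $i+t_0$ generations of its tree. The sequence has length at most $C^{i+1}$, and every configuration on it differs from the initial one in at most $C(i+1)^2$ vertices.
\end{lemma}

\begin{proof}
We define the sequence $A_i(u)$ recursively, with goodness always judged in the initial configuration. Let $A_0(u)$ be the sequence from Lemma~\ref{lem:moves}(c), and let the constant $B$ bound both its length and the number of vertices it involves.

For $i\ge1$, choose $s+1$ children of $u$ that are $(i-1)$-good. Call one of them, $y$, the \emph{donor} and the other $s$ the \emph{helpers}. The sequence $A_i(u)$ will leave the trees of the helpers as it found them. If $u$ is vacant, it is empty. Otherwise it consists of the following steps.
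\begin{enumerate}
\item Run $A_{i-1}(y)$.
\item If $i\ge2$, run $A_{i-2}$ at each helper of $y$. Step (1) has left their trees unchanged.
\item Run $A_{i-1}$ at each helper of $u$.
\item Exchange across $uy$.
\item Reverse steps (3) and (2).
\end{enumerate}
Before step (4), the vertex $y$, $s$ of its children and $s$ other children of $u$ are vacant. (For $i=1$, step (1) has already vacated $s$ children of~$y$.) So step (4) is legal. Step (5) is legal because the sequences being reversed are internal to trees that contain neither $u$ nor~$y$.

The net effect of $A_i(u)$ is confined to $u$, $y$ and the vertices changed by $A_{i-1}(y)$. It therefore changes at most $B+2i$ vertices. At any moment at most one recursive call is in progress, and at most $2s+1$ have been completed and not reversed. So the bound on the number of altered vertices grows by at most $(2s+1)(B+2i)+2$ from $i-1$ to~$i$. Finally, $A_i(u)$ consists of at most $4s+1$ recursive calls and one exchange, which bounds its length.
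\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $i=\lceil2\log_2\log n\rceil$. For $e=xy$, let $H_e$ be the subgraph spanned by the vertices within distance $i+t_0+1$ of~$e$. It has $(\log n)^{O(1)}$ vertices and at most one cycle.

Consider the $2k$ edges other than $e$ at $x$ or $y$. Call such an edge \emph{clean} if it is a bridge of $H_e$ whose far side is a tree. If the cycle meets $\{x,y\}$ then exactly two of these edges are not clean, and otherwise at most one is not. So each of $x$ and $y$ has at least $k-2\ge s$ clean edges. The clean edges lead to disjoint trees, each of which is $k$-ary for $i+t_0$ generations.

Let $\cG_e$ be the event that the far end of every clean edge is $i$-good. It does not depend on $\eta_x$ or $\eta_y$. By \eqref{eq:double}, $\mu_\rho(\cG_e^{\mathrm c})\le2k\cdot2^{-(\log n)^2}$. The measure $\nu$ is $\mu_\rho$ conditioned on an event of probability $\Omega(n^{-1/2})$, so $\nu(\cG_e^{\mathrm c})\le n^{-5}$ for large~$n$.

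For $\eta\in\cG_e$, Lemma~\ref{lem:economical} gives a swap from $\eta$ to $\eta^{xy}$ of length $(\log n)^{O(1)}$. Every configuration on it differs from $\eta$ in $O(i^2)$ vertices, all in $H_e$. A given configuration therefore lies on the swaps of at most $|H_e|^{O(i^2)}=\exp(O(i^3))$ configurations~$\eta$. As $\nu$ is uniform, Cauchy--Schwarz along the path gives
\[
\nu\bigl(\ind_{\cG_e}(\nabla_ef)^2\bigr)\le\exp(O(i^3))\sum_{e'\subset H_e}\nu\bigl(c_{e'}(\nabla_{e'}f)^2\bigr).
\]
Each $e'$ lies in $(\log n)^{O(1)}$ of the graphs $H_e$. Summing over $e$ completes the proof.
\end{proof}

We turn to densities above $\rho_c$, and first deal with the short cycles. Let $R=\lfloor(c\log n)/4\rfloor$, and form $E^*$ by choosing one edge from each cycle of length at most $2R$. The graph $G-E^*$ has girth greater than $2R$. By admissibility, at most one edge of $E^*$ lies within distance $2R$ of any vertex. Since $G$ is connected, it follows that $|E^*|\le n/R$. In particular, for each fixed $t$, only $o(n)$ vertices are within distance $t$ of $E^*$, and all but $o(n)$ balls of radius $t$ are trees.

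\begin{proof}[Proof of Proposition~\ref{prop:frozen}]
A monotone function has only countably many discontinuities. So we can choose $\rho'\in(\rho_c,\rho)$ at which $a(\cdot)$ is continuous and $\varphi(\rho')\ge\varphi(\rho-)-\eps/3$. Take $D$ from Lemma~\ref{lem:robust}.

Define levels on arcs by $\lambda_0\equiv3$ and $\lambda_{j+1}=\Psi_D^*(\lambda_j)$. Here $\Psi^*_D$ is evaluated on the tree of the arc, whose leaves are regarded as arcs of~$G$. The sequence $\lambda_j$ decreases. On $\T$, induction and Lemma~\ref{lem:robust} show that the law of $\lambda_j$ is at least $a(\rho')$ for every~$j$.

Let $\delta>0$ be any number so small that
\[
\kappa=4k^{2D}\delta\le\min\{1/2,\,e^{-10D/c}\}.
\]
Fix $j$ such that $\lambda_j\ne\lambda_{j+1}$ at a given arc of $\T$ with probability at most~$\delta$. Call an arc $(u,p)$ of $G$ \emph{forced} if $u$ is within distance $(j+1)D$ of $E^*$. Call it a \emph{seed} if it is forced or if $\lambda_j\ne\lambda_{j+1}$ there. Let $Z_0$ be the set of seeds. Obtain $Z_{i+1}$ from $Z_i$ by adding every arc whose tree of depth $D$ has at least two leaves in $Z_i$, and let $Z=\bigcup_iZ_i$.

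Set $\theta=\lambda_j$ outside $Z$ and $\theta=0$ on~$Z$. An arc outside $Z$ has at most one leaf in $Z$, so at that arc
\[
\Psi_D(\theta)\ge\Psi_D^*(\lambda_j)=\lambda_{j+1}=\theta .
\]
Thus $\theta\le\Psi_D(\theta)$ everywhere. By induction $\theta\le\ell_{iD}$ for all $i$, and hence
\begin{equation}\label{eq:offZ}
\ell\ge\lambda_j\quad\text{outside }Z .
\end{equation}

We now show that $Z$ is small. If $\alpha\in Z_i\setminus Z_{i-1}$, then $\alpha$ has two leaves in $Z_{i-1}$, of which at least one is not in $Z_{i-2}$ (with $Z_{-1}=\emptyset$). Repeating this, we find a full binary tree of height $i$ rooted at~$\alpha$. Each of its edges spans $D$ generations of the tree of $\alpha$, its internal nodes are not seeds, and its $q\ge i+1$ terminal nodes are seeds. There are at most $4^qk^{2Dq}$ possible trees with $q$ terminal nodes.

Let $I=\lfloor R/D\rfloor-j-2$ and suppose that $i\le I+1$. No internal node is forced, so the binary tree lies in $G-E^*$. So do the first $(j+1)D$ generations below each terminal node that is not forced. All of this is within $R$ generations of $\alpha$, where non-backtracking walks in $G-E^*$ end at distinct vertices. No terminal node descends from another. Hence the unforced terminal nodes are seeds independently, each with probability at most~$\delta$. At most $C_0=C_0(j,D)$ terminal nodes are forced, since they are distinct and all lie near a single edge of $E^*$. Therefore, for $0\le i\le I$,
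\begin{equation}\label{eq:cascade}
\PP(\alpha\in Z_{I+1}\setminus Z_i)\le\delta^{-C_0}\sum_{q>i}\kappa^q\le2\delta^{-C_0}\kappa^{i}.
\end{equation}

We have $\kappa^I=O(n^{-2})$, so \eqref{eq:cascade} with $i=I$ shows that whp $Z_{I+1}=Z_I$, and then $Z=Z_I$. For fixed $i$, all but $o(n)$ arcs $\alpha$ are so far from $E^*$ that no terminal node is forced in a tree of height at most~$i$. For these arcs $\PP(\alpha\in Z_i)\le\sum_{q\ge1}\kappa^q\le2\kappa$. Combining this with \eqref{eq:cascade} and letting $i\to\infty$ gives $\limsup_n\mathbb E|Z_I|/n\le2(k+1)\kappa$.

Let $Y$ be the number of vertices that satisfy the condition in \eqref{eq:F1} with $\lambda_j$ in place of~$\ell$. Then $\mathbb EY\ge\varphi(\rho')n-o(n)$. Also $\Var(Y)=O(n)$, since the condition has bounded range. By \eqref{eq:offZ}, $|F_1|\ge Y-|Z|$. The inequalities of Chebyshev and Markov now give
\[
\limsup_{n\to\infty}\PP\bigl(|F_1|<(\varphi(\rho-)-\eps)n\bigr)\le6(k+1)\kappa/\eps .
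\]
The left-hand side does not depend on $\delta$, so we may let $\delta\to0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:tree}, \ref{thm:tagged} and~\ref{thm:random}}\label{sec:proofs}

We use the standard construction of the processes on $\T$, for which local functions form a core~\cite{Lig}.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
At each arc $\ell_t=\ell$ for all large~$t$. So Lemma~\ref{lem:frozen} shows that the frozen particles on $\T$ are exactly those in $F_1$. The bounds on $\rho_c$ are in Lemma~\ref{lem:decay}, and (a) is Proposition~\ref{prop:poincare}.

If $\varphi(\rho)>0$, then with positive probability $o$ is occupied for ever. In an ergodic process the time average of $\eta_o$ would converge to $\rho<1$ almost surely. This proves (b). With Lemma~\ref{lem:decay}, it also proves non-ergodicity at $\rho_c$ when $s\le k-2$, and then $\gap(\rho_c)=0$. The function $\gap$ is an infimum of continuous functions of $\rho$, so it is upper semicontinuous. This completes the proof of~(c).
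\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tagged}]
Let $\mu^x=\mu(\,\cdot\mid\eta_x=1)$. The process $(\eta_t,X_t)$ is reversible for the measure $\pi=\sum_x\mu^x\otimes\delta_x$. Writing $f_x=f(\cdot,x)$, its Dirichlet form is
\[
\cE(f)=\frac12\sum_x\sum_{e\not\ni x}\mu^x\bigl(c_e(\nabla_ef_x)^2\bigr)+\frac12\sum_x\sum_{y\sim x}\mu^x\Bigl(c_{xy}(1-\eta_y)\bigl(f_y(\eta^{xy})-f_x(\eta)\bigr)^2\Bigr).
\]
Let each $f_x$ be local, with all but finitely many equal to zero. Put $m_x=\mu^x(f_x)$ and $V_x=\Var_{\mu^x}(f_x)$. By Proposition~\ref{prop:poincare}, $\sum_xV_x\le C\cE(f)$.

For adjacent $x$ and $y$, write
\[
m_y-m_x=\bigl(m_y-f_y(\eta^{xy})\bigr)+\bigl(f_y(\eta^{xy})-f_x(\eta)\bigr)+\bigl(f_x(\eta)-m_x\bigr).
\]
Square this, multiply by $c_{xy}(1-\eta_y)$ and integrate against $\mu^x$. The weight has a fixed positive integral, and the exchange maps $\mu^x$ on $\{\eta_y=0\}$ to $\mu^y$ on $\{\eta_x=0\}$. Summing over edges, we get
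\[
\sum_{xy\in E}(m_x-m_y)^2\le C'\Bigl(\cE(f)+\sum_xV_x\Bigr).
\]
The adjacency operator of $\T$ has norm $2\sqrt k$, so the left-hand side is at least $(k+1-2\sqrt k)\sum_xm_x^2$. Since $\|f\|_{L^2(\pi)}^2=\sum_x(m_x^2+V_x)$, there is a $\gamma>0$ with $\cE(f)\ge\gamma\|f\|_{L^2(\pi)}^2$.

The semigroup therefore has norm at most $e^{-\gamma t}$ on $L^2(\pi)$. Applied to the indicators of $\{X=o\}$ and $\{X\in A\}$, this gives $\PP(X_t\in A)\le e^{-\gamma t}|A|^{1/2}$. A ball of radius $r$ has at most $3k^r$ vertices. So with $v=\gamma/\log k$,
\[
\PP\bigl(\operatorname{dist}(o,X_t)\le vt\bigr)\le\sqrt3\,e^{-\gamma t/2}.
\]
The Borel--Cantelli lemma gives the result along integer times. The particle jumps at rate at most $k+1$, so the result extends to all times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
We may assume that $G$ is admissible.

(a) We use the logarithmic Sobolev inequality of Lee and Yau~\cite{LY} for the Bernoulli--Laplace model. It states that if $\nu$ is uniform on the configurations of $N$ particles on $n$ sites, $0<N<n$, then for an absolute constant $C$ and all $f$,
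\[
\Ent_\nu(f^2)\le C\log\Bigl(\frac{n^2}{N(n-N)}\Bigr)\,\frac1n\sum_{x,y}\nu\bigl((\nabla_{xy}f)^2\bigr),
\]
where $\Ent_\nu(h)=\nu(h\log h)-\nu(h)\log\nu(h)$ and the sum is over all pairs of sites.

We transfer this to $G$ by the usual comparison along paths. By the eigenvalue bound, there is an $m=O(\log n)$ such that the lazy random walk of $m$ steps goes from any $x$ to any $y$ with probability at least $1/(2n)$. The transposition of $x$ and $y$ is a product of transpositions of edges of such a walk, each used at most twice. Hence, in $L^2(\nu)$, $\|\nabla_{xy}f\|^2\le4m\sum_{e\in\text{walk}}\|\nabla_ef\|^2$. Averaging over walks with a uniform starting point gives
\begin{equation}\label{eq:lsi}
\Ent_\nu(f^2)\le O(\log^2n)\sum_{e\in E}\nu\bigl((\nabla_ef)^2\bigr).
\end{equation}

Let $h^\eta_t$ be the density of $P_t(\eta,\cdot)$ with respect to $\nu$, and set $H(t)=\sum_\eta\nu(\eta)\Ent_\nu(h_t^\eta)$. Apply \eqref{eq:lsi} to $f=\sqrt{h_t^\eta}$, and split the term of each edge $e$ according to whether $\cG_e$ holds. Proposition~\ref{prop:compare} bounds the part on $\cG_e$. For the other part we use $(\sqrt a-\sqrt b)^2\le a+b$ and the invariance of $\cG_e$ under the exchange across~$e$. This gives
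\[
\Ent_\nu(h_t^\eta)\le\Lambda\,\cD_\nu\bigl(\sqrt{h_t^\eta}\bigr)+O(\log^2n)\sum_{e\in E}\nu\bigl(\ind_{\cG_e^{\mathrm c}}h_t^\eta\bigr),
\]
where $\Lambda=\exp(O((\log\log n)^3))$.

Now average over $\eta\sim\nu$. By stationarity $\sum_\eta\nu(\eta)h_t^\eta\equiv1$, so the last term averages to at most $1/n$. For any finite reversible chain, $\frac{d}{dt}\Ent_\nu(h_t)\le-4\cD_\nu(\sqrt{h_t})$; see~\cite{DS}. Hence
\[
H(t)\le-\Lambda H'(t)+1/n\qquad(t>0).
\]
Since $H(0)\le n$, we obtain $H(t)\le1/n+ne^{-t/\Lambda}$, which is at most $2/n$ for $t\ge2\Lambda\log n$. Pinsker's inequality gives the bound on the total variation distance. In particular, some $P_t(\eta,\cdot)$ is within $o(1)$ of $\nu$, and it is supported on a single communicating class.

(b) The set $F_1(\eta)$ is non-decreasing in $\eta$. For fixed $\rho_1<\rho<\rho_2$, we can couple $\eta\sim\nu$ so that whp it lies between configurations with laws $\mu_{\rho_1}$ and $\mu_{\rho_2}$. Take $\rho_1$ close to~$\rho$. Then Proposition~\ref{prop:frozen} at density $\rho_1$ and Lemma~\ref{lem:frozen} give the lower bound on the number of frozen particles.

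For the upper bound, let $\varphi_t$ be defined like $\varphi$ but with $\ell_t$ in place of~$\ell$. Choose $t$, and then $\rho_2$, so that $\varphi_t(\rho_2)<\varphi(\rho)+\eps/2$. By Lemma~\ref{lem:frozen}, all but $o(n)$ frozen particles satisfy the condition in \eqref{eq:F1} with $\ell_t$. This condition is non-decreasing in $\eta$. Under $\mu_{\rho_2}$, the number of vertices that satisfy it has mean $\varphi_t(\rho_2)n+o(n)$ and variance $O(n)$, and the upper bound follows.

Finally, every configuration in the communicating class of $\eta$ is occupied on $F_1(\eta)$. So the class has $\nu$-measure at most $\rho^{|F_1(\eta)|}$. As $\varphi(\rho-)>0$, this is whp $e^{-\Omega(n)}$.
\end{proof}

\end{document}
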